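\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}

\title{The determinant has tensor rank $n^{o(n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that over every field the tensor rank of the $n\times n$ determinant is at most $2^{(2+o(1))n\sqrt{\log_2 n}}$. In characteristic zero the same bound holds for its Waring rank. Thus both ranks grow more slowly than any fixed positive power of $n!$. In particular, the tensor rank is far below the Bell number bound, and it cannot certify that a $\Z^n$-periodic triangulation of $\R^n$ has $n^{\Omega(n)}$ orbits of simplices.

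The formula is explicit. It comes from writing an arbitrary determinant as a single coefficient of a multivariate Hankel determinant, which has only $n^{1+o(1)}$ parameters.

We also show that replacing Hankel matrices by another linear space cannot bring the bound given by this argument below $(\ln n)^n$. Whether the rank is exponential in characteristic zero remains open.
\end{abstract}

\maketitle

\section{Main results}

A \emph{decomposition} of the determinant of an $n\times n$ matrix of variables $X=(x_{ij})$ over a field $\K$ is an identity
\[
\det X=\sum_{s=1}^r \ell_{s,1}\,\ell_{s,2}\cdots\ell_{s,n},
\]
in which $\ell_{s,i}$ is a linear form in the entries of the $i$th row of $X$. The least possible $r$ is the \emph{tensor rank} $\rank_\K({\det}_n)$. The Leibniz formula is a decomposition with $n!$ terms. The permanent differs from the determinant only in the signs, and for it Ryser's formula \cite{ryser} has fewer than $2^n$ terms. This paper shows that the signs cost less than any fixed positive power of $n!$.

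Derksen \cite{derksen} found a decomposition of the determinant with $(5/6)^{\lfloor n/3\rfloor}n!$ terms. Houston, Goucher, and Johnston \cite{hgj} found one with $B_n$ terms, where $B_n$ is the Bell number, and Ju, Choi, and Kim \cite{jck} recently reduced this to $B_n-2^{n-1}+n+1$. All these numbers are of the form $n^{(1-o(1))n}$. In a fixed positive characteristic the formula of \cite{hgj} has only exponentially many non-zero terms, and over the field with two elements it is optimal \cite{ragel}. In characteristic zero, Han, Ju, and Kim \cite{hjk} proved the lower bound $n^{n-1}/(n-1)!=e^{(1-o(1))n}$.

The gap between $2^{\Theta(n)}$ and $2^{\Theta(n\log n)}$ matters in topology. Avvakumov and Karasev \cite{ak} showed that a $\Z^n$-periodic triangulation of $\R^n$ with $r$ orbits of $n$-simplices produces a decomposition of the determinant with $r$ terms. They expressed the hope that $\rank_\R({\det}_n)$ is superexponential, and that it lies closer to $B_n$ than to the known lower bound.

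The main result of this paper is the following.

\begin{theorem}
\label{theorem:tensor}
Let $\K$ be any field, let $n\geq 2$, and put $\lambda=\sqrt{\log_2 n}$. Then
\[
\rank_\K({\det}_n)\leq \bigl(90\,\lambda\,4^{\lambda}\bigr)^n=2^{(2+o(1))\,n\sqrt{\log_2 n}}.
\]
\end{theorem}

Consequently, for every $\varepsilon>0$ and all large $n$ the rank is less than $(n!)^\varepsilon$, and less than $B_n^\varepsilon$. This rules out the second part of the hope above. It also shows that no lower bound of the form $n^{\Omega(n)}$ for triangulations can be deduced from the tensor rank of the determinant. We do not settle the first part: the bound in Theorem~\ref{theorem:tensor} is still superexponential. The gain is asymptotic, and for small $n$ the earlier formulas are shorter.

The second result treats the determinant as a polynomial in $n^2$ variables, with no regard to the rows.

\begin{definition}[Waring rank]
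The \emph{Waring rank} of a homogeneous polynomial $F$ of degree $n$ is the least $r$ such that $F$ is a linear combination of the $n$th powers of $r$ linear forms.
\end{definition}

For the determinant, Johns and Teitler \cite{jt} proved the upper bound $n\cdot n!$ over $\C$. For large $n$ this was improved to $2^{n-1}B_n$ in \cite{hgj}, and slightly further in \cite{jck}. On the other hand, the partial derivatives of $\det X$ of all orders span a space of dimension only $D=\binom{2n}{n}$. Bhargava and Tengse \cite{bt} discuss the question whether Waring rank is polynomially bounded by this dimension and the number of variables. They name the determinant as the only candidate counterexample known to them.

\begin{theorem}
\label{theorem:waring}
Let $\K$ have characteristic zero, let $n\geq 2$, and put $\lambda=\sqrt{\log_2 n}$. Then the Waring rank of the $n\times n$ determinant over $\K$ is at most $\bigl(90\,\lambda\,4^{\lambda}\bigr)^n$.
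\end{theorem}

In terms of $D$, the bounds quoted above are $D^{\Theta(\log\log D)}$, and the new one is $D^{O(\sqrt{\log\log D})}$.

\begin{remark}
Using other cohomology classes of the torus $T^n$ in the argument of \cite{ak} does not get around Theorem~\ref{theorem:tensor}. The ring $H^*(T^n;\R)$ is the exterior algebra of $\R^n$. Lift each basis element $e_{i_1}\wedge\dots\wedge e_{i_q}$, $i_1<\dots<i_q$, to $e_{i_1}\otimes\dots\otimes e_{i_q}$. For $n_1+\dots+n_m=n$, this exhibits the cup product
\[
H^{n_1}(T^n;\R)\times\dots\times H^{n_m}(T^n;\R)\to H^n(T^n;\R)=\R
\]
as a restriction of ${\det}_n$ with its arguments collected into $m$ groups. So the rank of this $m$-linear form is at most $\rank_\R({\det}_n)$.
\end{remark}

Both theorems follow from one explicit formula, in which the linear forms may involve all the entries of $X$.

\begin{theorem}
\label{theorem:products}
Let $k,d\geq 2$ be integers with $k^d\geq n$, and put $c=d(k-1)+1$. Over any field with at least $c$ elements, $\det X$ is a sum of at most
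\[
c^n\binom{(2k-1)^d}{n}
\]
products of $n$ linear forms.
\end{theorem}

In the language of complexity theory, this gives \emph{homogeneous} depth three circuits of size $2^{O(n\sqrt{\log n})}$ for the determinant. Much smaller inhomogeneous depth three circuits were found by Gupta, Kamath, Kayal, and Saptharishi \cite{gkks}. Those multiply far more than $n$ affine forms at a time, so their size does not bound either of the two ranks.

Several ingredients of the proof are known. Lemma~\ref{lemma:wiebe} is a special case of Wiebe's lemma \cite{wiebe}, the algebraic form of the transformation law for residues. Lemma~\ref{lemma:coefficient} is the coefficient formula of the Combinatorial Nullstellensatz \cite{schauz,lason,kp}. We include short proofs of both. Pratt \cite{pratt} used the Cauchy--Binet expansion of Hankel determinants and the fact that their Waring rank is only exponential. Dividing by means of a truncated geometric series is a device of Strassen \cite{strassen}, and the choice $d\approx\sqrt{\log n}$ is familiar from Behrend's construction \cite{behrend}. The new step is the reduction of the general determinant to a Hankel one, made possible by Proposition~\ref{proposition:hankel}.

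In Section~\ref{section:limits} we examine how far this kind of reduction can go.

\section{Proofs}

Throughout, $y=(y_1,\ldots,y_n)^T$ is a column of auxiliary variables, and $y^{[c]}=(y_1^c,\ldots,y_n^c)^T$. We begin with the two known lemmas.

\begin{lemma}
\label{lemma:wiebe}
Let $X$ be an $n\times n$ matrix over a commutative ring $A$, and let $c\geq 1$. Suppose that an $n\times n$ matrix $H$ over $A[y_1,\ldots,y_n]$ satisfies
\begin{equation}
\label{equation:main}
Hy=Xy^{[c]}.
\end{equation}
Then the coefficient of $(y_1\cdots y_n)^{c-1}$ in $\det H$ is equal to $\det X$.
\end{lemma}

\begin{proof}
Put $R=A[y_1,\ldots,y_n]$ and $I=(y_1^c,\ldots,y_n^c)\subset R$. The matrix
\[
H'=X\cdot\diag(y_1^{c-1},\ldots,y_n^{c-1})
\]
also satisfies \eqref{equation:main}, and $\det H'=(y_1\cdots y_n)^{c-1}\det X$. The monomial $(y_1\cdots y_n)^{c-1}$ does not occur in any element of $I$. So it is enough to prove that $\det H-\det H'\in I$.

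Let $\partial$ be the Koszul differential on the exterior algebra of $R^n$, that is, the $R$-linear antiderivation sending the basis vector $e_i$ to $y_i$. Denote the rows of $H$ and $H'$ by $h_i,h_i'\in R^n$. Equation \eqref{equation:main} gives
\[
\partial h_i=\partial h_i'\in I.
\]
The $R$-linear relations among the variables $y_1,\ldots,y_n$ are generated by the trivial ones, $y_ae_b-y_be_a=\partial(e_a\wedge e_b)$. Hence $h_i-h_i'=\partial\omega_i$ for some $\omega_i\in\Lambda^2R^n$. Replacing the rows one at a time, we get
\[
h_1\wedge\dots\wedge h_n-h_1'\wedge\dots\wedge h_n'=\sum_{i=1}^n(-1)^{i-1}(\partial\omega_i)\wedge\eta_i,
\]
where $\eta_i=h_1'\wedge\dots\wedge h_{i-1}'\wedge h_{i+1}\wedge\dots\wedge h_n$.

The product $\omega_i\wedge\eta_i$ has degree $n+1$, so it is zero. Applying $\partial$ to it gives $(\partial\omega_i)\wedge\eta_i=-\omega_i\wedge\partial\eta_i$. Since $\partial$ maps every factor of $\eta_i$ into $I$, all the coefficients of $\partial\eta_i$ lie in $I$. Therefore $\det H-\det H'\in I$.
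\end{proof}

\begin{lemma}
\label{lemma:coefficient}
Let $C\subset\K$ have $c$ elements, and for $a\in C$ put $w(a)=\prod_{b\in C\setminus\{a\}}(a-b)^{-1}$. Let $F(y_1,\ldots,y_n)$ be a polynomial of total degree at most $n(c-1)$ with coefficients in a commutative $\K$-algebra. Then the coefficient of $(y_1\cdots y_n)^{c-1}$ in $F$ is
\[
\sum_{a\in C^n}w(a_1)\cdots w(a_n)\,F(a).
\]
\end{lemma}

\begin{proof}
For $0\leq m\leq c-1$, compare the coefficients of $u^{c-1}$ in the Lagrange interpolation formula for $u^m$ on $C$. This shows that $\sum_{a\in C}w(a)a^m$ is $1$ for $m=c-1$ and is $0$ for $m<c-1$. So the formula is correct for $F=(y_1\cdots y_n)^{c-1}$. Every other monomial of degree at most $n(c-1)$ has an exponent smaller than $c-1$, and for it the sum vanishes.
\end{proof}

Here is the idea of the rest of the proof. Equation \eqref{equation:main} has many solutions $H$, and by the two lemmas $\det X$ is a linear combination of $c^n$ values of $\det H$ for any homogeneous one. We look for a solution in a space of matrices with few parameters. Think of $y_1,\ldots,y_n$ as the values of a polynomial $Y(t_1,\ldots,t_d)$ at $n$ points, and take for $H$ the matrix of a \emph{Hankel} bilinear form $(f,g)\mapsto\Phi(fg)$, where $\Phi$ is a linear functional on polynomials. Then \eqref{equation:main} prescribes $\Phi$ on multiples of $Y$, so solving it amounts to dividing by $Y$.

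Near the $j$th point we can divide using a geometric series, and only powers of $y_j$ appear in the denominators. For $d=1$ we would need $n$ terms of the series. With $d$ variables about $dn^{1/d}$ terms are enough, while the space of products $fg$ has dimension about $2^dn$. The two costs balance at $d\approx\sqrt{\log_2 n}$.

\begin{proposition}
\label{proposition:hankel}
Let $k\geq 2$ and $d\geq 1$ satisfy $k^d\geq n$, and let $\K$ have at least $2k-1$ elements. Put $c=d(k-1)+1$ and $N=(2k-1)^d$. Then there exist an $n\times N$ matrix $E$ over $\K$ and polynomials $\ell_1,\ldots,\ell_N\in\K[X,y]$, homogeneous of degree $1$ in the entries of $X$ and of degree $c-1$ in $y$, such that
\[
H=E\cdot\diag(\ell_1,\ldots,\ell_N)\cdot E^T
\]
satisfies $Hy=Xy^{[c]}$.
\end{proposition}

\begin{proof}
Put $R=\K[X,y]$ and let $t=(t_1,\ldots,t_d)$ be new variables. Denote by $P_m\subset R[t]$ the $R$-module of polynomials of degree less than $m$ in each of $t_1,\ldots,t_d$.

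Take a set $G\subset\K$ with $k$ elements and choose distinct points $p_1,\ldots,p_n$ of the grid $G^d$. Lagrange interpolation on this grid gives polynomials $L_1,\ldots,L_n\in P_k$, with coefficients in $\K$, such that $L_i(p_j)=\delta_{ij}$. Put
\[
Y=y_1L_1+\dots+y_nL_n,
\qquad\text{so that}\qquad Y(p_j)=y_j.
\]

For each $j$ define an $R$-linear map $T_j\colon R[t]\to P_k$ as follows: expand a polynomial in the monomials
\[
(t_1-p_{j,1})^{\alpha_1}\cdots(t_d-p_{j,d})^{\alpha_d},
\]
and discard every monomial having an exponent that is at least $k$. This map has two properties.
\begin{itemize}
\item It is the identity on $P_k$, because a translation does not increase the degree in any variable.
\item It is zero on $\mathfrak m_j^c$, where $\mathfrak m_j\subset R[t]$ is the ideal of polynomials vanishing at $t=p_j$. Indeed, if $\alpha_1+\dots+\alpha_d\geq c=d(k-1)+1$, then some exponent is at least $k$.
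\end{itemize}

Now put
\[
Q_j=\sum_{m=0}^{c-1}y_j^{c-1-m}(y_j-Y)^m\in R[t].
\]
This polynomial does not involve $X$ and is homogeneous of degree $c-1$ in $y$. Writing $Y=y_j-(y_j-Y)$, we see that
\[
YQ_j=y_j^c-(y_j-Y)^c.
\]
Since $y_j-Y\in\mathfrak m_j$, the two properties of $T_j$ give
\begin{equation}
\label{equation:division}
T_j(fYQ_j)=y_j^c\,f\qquad\text{for all } f\in P_k.
\end{equation}

Define an $R$-linear functional $\Phi\colon R[t]\to R$ and an $n\times n$ matrix $H$ by
\[
\Phi(f)=\sum_{m=1}^n\sum_{j=1}^n x_{mj}\cdot\bigl(T_j(fQ_j)\bigr)(p_m),
\qquad
H_{ij}=\Phi(L_iL_j).
\]
By $R$-linearity and \eqref{equation:division},
\[
(Hy)_i=\Phi(L_iY)=\sum_{m,j}x_{mj}\,y_j^c\,L_i(p_m)=\sum_{j}x_{ij}\,y_j^c.
\]
Thus $Hy=Xy^{[c]}$.

To factor $H$, take a set $G'\subset\K$ with $2k-1$ elements. Let $z_1,\ldots,z_N$ be the points of the grid $(G')^d$, and let $M_1,\ldots,M_N\in P_{2k-1}$ be its Lagrange polynomials, which have coefficients in $\K$. Every product $L_iL_j$ belongs to $P_{2k-1}$, so
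\[
L_iL_j=\sum_{s=1}^N L_i(z_s)L_j(z_s)M_s.
\]
Applying $\Phi$, we obtain the required factorization with
\[
E_{is}=L_i(z_s),\qquad \ell_s=\Phi(M_s).
\]
By the definition of $\Phi$, each $\ell_s$ is homogeneous of degree $1$ in $X$ and of degree $c-1$ in $y$.
\end{proof}

For example, when $n=k=2$ and $d=1$, we have $c=2$ and the construction gives
\[
H=\begin{bmatrix}
x_{11}y_1-x_{21}y_2 & x_{21}y_1+x_{12}y_2\\
x_{21}y_1+x_{12}y_2 & x_{22}y_2-x_{12}y_1
\end{bmatrix}.
\]
The coefficient of $y_1y_2$ in $\det H$ is $x_{11}x_{22}+x_{12}x_{21}-2x_{12}x_{21}=\det X$.

\begin{proof}[Proof of Theorem~\ref{theorem:products}]
Since $d\geq 2$, the field has at least $c\geq 2k-1$ elements, and Proposition~\ref{proposition:hankel} applies. For an $n$-element set $S\subset\{1,\ldots,N\}$, let $E_S$ be the square matrix formed by the corresponding columns of $E$. The Cauchy--Binet formula gives
\[
\det H=\sum_{|S|=n}(\det E_S)^2\prod_{s\in S}\ell_s(X,y).
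\]
This polynomial is homogeneous of degree $n(c-1)$ in $y$. By Lemma~\ref{lemma:wiebe} with $A=\K[X]$, its coefficient at $(y_1\cdots y_n)^{c-1}$ is $\det X$. Choose any $C\subset\K$ with $c$ elements and extract this coefficient by Lemma~\ref{lemma:coefficient}:
\begin{equation}
\label{equation:formula}
\det X=\sum_{a\in C^n}\ \sum_{|S|=n}w(a_1)\cdots w(a_n)\,(\det E_S)^2\prod_{s\in S}\ell_s(X,a).
\end{equation}
Each $\ell_s(X,a)$ is a linear form in the entries of $X$, and the scalar in front of a product can be absorbed into one of its factors. The number of summands is $c^n\binom Nn$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:tensor}]
Choose the parameters
\[
d=\lfloor\lambda\rfloor+1,\qquad \mu=n^{1/d},\qquad k=\lceil\mu\rceil,
\]
and put $c=d(k-1)+1$ and $N=(2k-1)^d$. As $n\geq2$, we have $\lambda\geq 1$, so $k,d\geq 2$ and $k^d\geq n$. From $\mu=2^{\lambda^2/d}$ and $d-1\leq\lambda<d$ we get $2^{d-2}\leq\mu\leq 2^\lambda$. In particular, $d\leq 2^{d-1}\leq 2\mu$. Using $k-1<\mu$, we obtain
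\[
c\leq(\lambda+1)2^\lambda+1\leq 3\lambda\,2^\lambda
\]
and
\[
N\leq(2\mu+1)^d=2^dn\Bigl(1+\frac1{2\mu}\Bigr)^d\leq e\,2^dn\leq 2e\,2^\lambda n.
\]
Therefore
\begin{equation}
\label{equation:count}
c^n\binom Nn\leq\Bigl(\frac{ecN}{n}\Bigr)^n\leq\bigl(6e^2\lambda\,4^\lambda\bigr)^n\leq\bigl(45\,\lambda\,4^\lambda\bigr)^n.
\end{equation}

Suppose first that $\K$ has at least $c$ elements. Let $\pi$ be the linear map on polynomials in $X$ that keeps the monomials containing exactly one variable from each row and discards the others. It fixes $\det X$. Given linear forms $f_1,\ldots,f_n$, write $f_j=f_{1j}+\dots+f_{nj}$, where $f_{ij}$ depends only on the $i$th row. By inclusion and exclusion, that is, by Ryser's formula,
\[
\pi(f_1\cdots f_n)=\sum_{\sigma\in S_n}\prod_{i=1}^n f_{i,\sigma(i)}
=\sum_{J\subset\{1,\ldots,n\}}(-1)^{n-|J|}\prod_{i=1}^n\Bigl(\sum_{j\in J}f_{ij}\Bigr).
\]
So applying $\pi$ to \eqref{equation:formula} yields a decomposition of $\det X$ with at most $2^nc^n\binom Nn$ terms. By \eqref{equation:count}, this is within the stated bound.

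Suppose now that $\K$ has fewer than $c$ elements, so that its characteristic $p$ is positive and less than $c$. Theorem~2 of \cite{hgj} gives a decomposition of $\det X$ with integer coefficients, whose terms are indexed by the families $\mathcal P$ of pairwise disjoint non-empty subsets of $\{1,\ldots,n\}$. The term of $\mathcal P$ carries the factor $|\mathcal P|!$, so over $\K$ it vanishes unless $|\mathcal P|\leq p-1$. Each remaining family consists of the non-empty fibers over $1,\ldots,p-1$ of some map $\{1,\ldots,n\}\to\{0,1,\ldots,p-1\}$. Hence the rank is at most $p^n<c^n\leq(3\lambda\,2^\lambda)^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:waring}]
The field is infinite, so \eqref{equation:formula} holds with the same parameters as above. In characteristic zero we have the polarization identity
\[
f_1\cdots f_n=\frac1{n!}\sum_{J\subset\{1,\ldots,n\}}(-1)^{n-|J|}\Bigl(\sum_{j\in J}f_j\Bigr)^n.
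\]
It turns each summand of \eqref{equation:formula} into a linear combination of at most $2^n$ powers of linear forms. The bound follows from \eqref{equation:count}.
\end{proof}

\section{Limits of the construction}
\label{section:limits}

The proof uses little about Hankel matrices beyond the solvability of \eqref{equation:main} and the small number of parameters. Call a linear space $\mathcal H$ of $n\times n$ matrices over $\K$ \emph{$c$-universal} if for all $i,j$ there is a matrix $H^{ij}\in\mathcal H\otimes\K[y]$ with
\[
H^{ij}y=y_j^c\,e_i.
\]
Proposition~\ref{proposition:hankel} provides such a space, consisting of the matrices $E\Delta E^T$ with $\Delta$ diagonal. For it, both $c$ and $\dim\mathcal H/n$ are $2^{O(\sqrt{\log n})}$.

\begin{proposition}
\label{proposition:universal}
Suppose that $\K$ has at least $c$ elements and that there is a $c$-universal space of dimension $m$. Then $\det X$ is a sum of at most $c^n\binom{m+n-1}{n}$ products of $n$ linear forms.
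\end{proposition}

\begin{proof}
Passing to homogeneous components, we may assume that every $H^{ij}$ is homogeneous of degree $c-1$. The matrix $H=\sum_{i,j}x_{ij}H^{ij}$ satisfies \eqref{equation:main}. Its $m$ coordinates in a basis of $\mathcal H$ are linear in $X$, and $\det H$ is a linear combination of the $\binom{m+n-1}{n}$ monomials of degree $n$ in these coordinates. Now apply Lemmas~\ref{lemma:wiebe} and~\ref{lemma:coefficient}.
\end{proof}

A $c$-universal space with $c=O(1)$ and $m=O(n)$ would thus give an exponential formula for the determinant. No such space exists. The next estimate is an analogue of the Katz--Trevisan bound \cite{kt} for locally decodable codes.

\begin{proposition}
\label{proposition:limit}
For $n\geq 2$, every $c$-universal space has dimension $m\geq(1-1/e)\,n^{1+1/c}$. Consequently, the number $c^n\binom{m+n-1}{n}$ is at least $\bigl((e-1)\ln n\bigr)^n$.
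\end{proposition}

\begin{proof}
The map $\mathcal H\otimes\K[y]\to\K[y]^n$ given by $H\mapsto Hy$ is $\K[y]$-linear and raises degrees by one. Its image contains all vectors with entries in the ideal $(y_1^c,\ldots,y_n^c)$. Comparing dimensions in each degree and summing the Hilbert series, we get for all $0<\tau<1$
\[
\frac{m\tau}{(1-\tau)^n}\geq n\cdot\frac{1-(1-\tau^c)^n}{(1-\tau)^n}.
\]
Take $\tau=n^{-1/c}$. Then $(1-\tau^c)^n\leq 1/e$, which gives the first claim. For the second, use $\binom{m+n-1}{n}\geq(m/n)^n$ and $c\,n^{1/c}\geq e\ln n$. The latter is the inequality $e^u\geq eu$ for $u=(\ln n)/c$.
\end{proof}

\begin{remark}
Any real decomposition as short as ours involves very large cancellations. Give $(\R^n)^{\otimes n}$ the Euclidean norm, so that $\|{\det}_n\|^2=n!$. By Hadamard's inequality, the scalar product of ${\det}_n$ with a decomposable tensor is at most the norm of that tensor. Hence the norms of the terms in a decomposition add up to at least $n!$; see \cite{derksen}. If there are only $n^{o(n)}$ terms, one of them is at least $n^{n/2-o(n)}$ times longer than ${\det}_n$ itself.

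In the decompositions of \cite{ak} each term is, up to sign, a tensor product of $n$ edge vectors of the triangulation. When these vectors have length $O(\sqrt n)$, the same inequality forces at least $n^{n/2-o(n)}$ orbits of $n$-simplices. By Theorem~\ref{theorem:tensor}, for such triangulations the number of orbits exceeds every fixed power of $\rank_\R({\det}_n)$ once $n$ is large.
\end{remark}

Proposition~\ref{proposition:limit} leaves room for a better universal space to lower the exponent in Theorem~\ref{theorem:tensor} from $O(n\sqrt{\log n})$ to $O(n\log\log n)$. An exponential formula in characteristic zero, if there is one, requires an idea beyond Proposition~\ref{proposition:universal}.

\end{document}
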